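\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Tc}{\Tt_{\rm cov}}
\newcommand{\NO}[1]{\mathcal{NO}_{#1}}
\newcommand{\NOr}[1]{\mathcal{NO}^{\rm r}_{#1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\clsp}{\operatorname{\overline{span}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

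\title[Artin groups are quasi-lattice ordered]
{Artin groups are quasi-lattice ordered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Artin group is quasi-lattice ordered by its
positive monoid. Equivalently, an element which is a fraction
$ab^{-1}$ of positive elements has exactly one such expression in
lowest terms. This answers a question going back to Crisp and Laca,
and establishes the depth-four case of Dehornoy's conjecture on
multifraction reduction. The proof uses spherical twists on the
derived category of a preprojective algebra. It follows that every
Artin monoid satisfies the Toeplitz condition, and that the
Cuntz-Nica-Pimsner algebras of Sims and Yeend are defined over every
Artin monoid. For finitely generated Artin monoids with no spherical
component, and product systems with injective left actions, we show
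that the reduced Cuntz-Nica-Pimsner algebra is the smallest
$C^*$-algebra generated by an injective Nica covariant
representation. No gauge coaction or aperiodicity hypothesis is
needed.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to show that the class of
quasi-lattice ordered groups contains all Artin groups. This class is
the setting for the Toeplitz algebras of Nica \cite{Nica}, the
compactly aligned product systems of Fowler \cite{F}, and the
Cuntz-Nica-Pimsner algebras of Sims and Yeend \cite{SY}. The question
comes from operator algebras, it has a second history in
combinatorial group theory, and our answer uses representation
theory. We therefore begin with some background.

\subsection{Quasi-lattice orders and Artin groups}\label{sec:intro artin}

A submonoid $P$ of a group $G$ with $P \cap P^{-1} = \{e\}$ orders $G$
by $g \le h \iff g^{-1}h \in P$. Nica called $(G,P)$ quasi-lattice
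ordered when least upper bounds in $P$ exist whenever upper bounds in
$P$ do. Under this condition, compressing the regular representation
of $G$ to $\ell^2(P)$ produces only the operators $V_aV_b^*$ and $0$,
where $V$ is the regular representation of $P$. The basic examples are
free groups and free abelian groups, and Artin groups form the natural
family containing both.

Artin groups of spherical type are lattice ordered by the work of
Brieskorn and Saito \cite{BS} and Deligne \cite{Del}. Crisp and Laca
\cite{CL1} proved that graph products preserve quasi-lattice orders,
which settles the right-angled case. They left open the following
question.
\begin{itemize}
\item[(Q)] Is every Artin group quasi-lattice ordered by its positive
    monoid?
\end{itemize}

Two general facts come close to an answer. Elements of an Artin monoid
$P$ which have a common right multiple have a least one \cite{BS}, and
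$P$ embeds in the Artin group $G$ by a theorem of Paris \cite{Paris}.
But (Q) concerns upper bounds of arbitrary elements of $G$. To answer
it one must understand the equation
\begin{equation}\label{eq:four}
ab^{-1} = cd^{-1} \qquad (a,b,c,d \in P),
\end{equation}
and when $b$ and $d$ are not known to have a common multiple there is
no evident way to convert \eqref{eq:four} into an equation in $P$.

The same equation arises in Dehornoy's approach to the word problem
\cite{Deh1, Deh2}. He introduced a rewriting system for alternating
products $a_1a_2^{-1}a_3 \cdots a_n^{\pm1}$ of positive elements, and
conjectured that it detects the products which are trivial in $G$. For
depth $n = 2$ this is Paris's theorem. For $n = 4$ it amounts to the
assertion that every solution of \eqref{eq:four} has what he calls a
central cross:
\begin{equation}\label{eq:cross}
a = xu,\quad b = yu,\quad c = xv,\quad d = yv
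\qquad\text{for some } x,y,u,v \in P.
\end{equation}
This assertion is equivalent to a positive answer to (Q). Dehornoy's
results establish it for Artin groups of type FC. To our knowledge the
general case has remained open.

\subsection{$C^*$-algebras associated to product systems}

Sims and Yeend \cite{SY} associated a $C^*$-algebra $\NO{X}$ to a
compactly aligned product system $X$ over a quasi-lattice ordered
group. They wanted its coefficient algebra $A$ to embed in it, and to
detect faithfulness of its representations on the fixed-point algebra.
Their evidence for nonabelian groups was Crisp and Laca's theorem
\cite{CL2} that the boundary quotient of a right-angled Artin group
with trivial centre is simple.

For injective left actions, Carlsen, Larsen, Sims and Vittadello
\cite{CLSV} showed that the reduced algebra $\NOr{X}$ is co-universal
for those injective Nica covariant representations which carry a gauge
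coaction. Constructions and theorems of this kind have since been
extended beyond quasi-lattice orders \cite{DKKLL, Sehnem}, so that
they reach Artin monoids without deciding (Q). Crisp and Laca's
theorem, however, involves no coaction. It is natural to ask over
which Artin monoids the coaction can be dispensed with for all product
systems with injective left actions.

\subsection{Outline of the paper}

Our main result, Theorem~\ref{thm:main}, answers (Q) positively, with
no restriction on the Coxeter matrix.

In Section~\ref{sec:action} we let $G$ act on a triangulated category
with a bounded $t$-structure. The action is assembled from known
parts: the spherical twists of Seidel and Thomas \cite{ST}, and the
reduction to simply laced diagrams used by Crisp \cite{Crisp} and
Paris \cite{Paris}. In Section~\ref{sec:lub} we show that this action
detects the first and last letters of a positive element. Positive
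elements have been read off from categorical actions before, by Brav
and Thomas \cite{BT} in types $ADE$ and by Jensen \cite{Jensen} in
general, and Aihara and Mizuno \cite{AM} described the order on the
whole group by tilting complexes in Dynkin type. The new step is
Proposition~\ref{prp:common letter}. From a fraction $g$ in lowest
terms with nontrivial numerator it extracts a single generator which
begins \emph{every} positive upper bound of $g$. We do not need to
know whether the action is faithful.

Section~\ref{sec:algebras} returns to $C^*$-algebras. We deduce the
Toeplitz condition for Artin monoids, prove a uniqueness theorem for
$\NOr{X}$, and answer the question of the preceding subsection for
finitely generated Artin monoids in Corollary~\ref{cor:simple}.

\section{Definitions}

Here we fix notation and state the results that we shall quote.

\subsection{Artin groups}\label{sec:def artin}

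Let $P$ be a submonoid of a group $G$ with $P \cap P^{-1} = \{e\}$,
and order $G$ as in Section~\ref{sec:intro artin}. The pair $(G,P)$ is
\emph{quasi-lattice ordered} if any two elements of $G$ with a common
upper bound in $P$ have a least common upper bound in $P$. For
$p,q \in P$ we denote this bound by $p \vee q$. We write
$p \vee q < \infty$ if it exists and $p \vee q = \infty$ if it does
not.

A \emph{Coxeter matrix} on a set $S$ assigns to distinct $s,t \in S$ a
number $m_{st} = m_{ts} \in \{2,3,\dots,\infty\}$. The associated
\emph{Artin group} $G$ has generators $S$ and relations
\begin{equation}\label{eq:artin}
\underbrace{sts\cdots}_{m_{st}} = \underbrace{tst\cdots}_{m_{st}}
\qquad\text{whenever } m_{st} < \infty.
\end{equation}
The \emph{Artin monoid} $P$ is the submonoid generated by $S$. By
\cite{Paris}, \eqref{eq:artin} is also a presentation of $P$ as a
monoid. The relations preserve length, so each $p \in P$ has a
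well-defined length and $P \cap P^{-1} = \{e\}$. Reversal of words is
an anti-automorphism of $P$. For $R \subset S$ we write $G_R$ and
$P_R$ for the subgroup and the submonoid generated by $R$.

We say that a fraction $ab^{-1}$, with $a,b \in P$, is \emph{in lowest
terms} if there is no $s \in S$ for which $a,b \in Ps$. Cancelling
letters puts any fraction in lowest terms.

A \emph{component} of $S$ is a connected component of the graph in
which $s$ and $t$ are adjacent when $m_{st} \ge 3$. A finite set
$R \subset S$ is \emph{spherical} if the corresponding Coxeter group
is finite. In Section~\ref{sec:boundary} we use the following facts
from \cite{BS}. A finite set $R \subset S$ has an upper bound in $P$
if and only if it is spherical. In that case any two elements of $P_R$
have an upper bound in $P_R$, and $P_R$ has nontrivial centre unless
$R$ is empty. If $m_{st} < \infty$, then $s \vee t$ is the element
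\eqref{eq:artin}.

\subsection{Bounded $t$-structures and spherical twists}

Let $\Dd$ be a triangulated category with a bounded $t$-structure. We
write $\Aa$ for its heart and $H^n : \Dd \to \Aa$ for the cohomology
functors. Thus $\Dd^{\le n}$ and $\Dd^{\ge n}$ consist of the objects
whose cohomology lies in degrees at most $n$ and at least $n$
respectively, and for $M \in \Aa$ the object $M[-n]$ lies in degree
$n$.

If $Y' \to Y \to Y'' \to Y'[1]$ is a distinguished triangle, we call
$Y$ an \emph{extension} of $Y'$ and $Y''$. We usually omit the last
arrow. Each of $\Dd^{\le n}$, $\Dd^{\ge n}$ and $\Aa$ is closed under
extensions, and the triangles with all three terms in $\Aa$ are the
short exact sequences. If every object of $\Aa$ has finite length,
then $\Dd^{\ge n}$ is generated under extensions by the objects
$E[-k]$ with $E$ simple and $k \ge n$.

The next theorem is our one substantial input. The category in it is
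the derived category of complexes, with finite-length total
cohomology, over the completed preprojective algebra of $\Gamma$. The
statements about twists are those of \cite[Section~2]{ST}; see
\cite{BIRS, Ikeda} for the preprojective setting.

\begin{theorem}\label{thm:twists}
Let $\Gamma$ be a finite connected graph without loops which is not a
Dynkin diagram of type $A$, $D$ or $E$. Let $I$ be its vertex set, and
let $n_{ij}$ be the number of edges joining $i$ and $j$. There is a
$\CC$-linear triangulated category $\Dd$ with a bounded $t$-structure
such that the following hold.
\begin{enumerate}
\item Every object of the heart $\Aa$ has finite length, and the
    isomorphism classes of simple objects are represented by objects
    $E_i$, $i \in I$.
\item The space $\Hom(E_i,E_j[n])$ has dimension $1$ if $i = j$ and
    $n \in \{0,2\}$, has dimension $n_{ij}$ if $i \ne j$ and $n = 1$,
    and is zero otherwise.
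\item There are exact autoequivalences $T_i$ of $\Dd$ and, for each
    object $Y$, triangles
    \[
    \bigoplus_n \Hom(E_i,Y[n]) \otimes E_i[-n] \to Y \to T_iY
    \]
    in which the first map is evaluation.
\item If $n_{ij} = 0$ then $T_iT_j \cong T_jT_i$, and if $n_{ij} = 1$
    then $T_iT_jT_i \cong T_jT_iT_j$.
\end{enumerate}
\end{theorem}

Taking $Y$ simple in (3), we see that $T_iE_i \cong E_i[-1]$, and that
for $j \ne i$ there is an exact sequence
\begin{equation}\label{eq:single twist}
0 \to E_j \to T_iE_j \to E_i^{\,n_{ij}} \to 0
\end{equation}
in $\Aa$. The Grothendieck group of $\Dd$ is free on the classes
$\alpha_i$ of the $E_i$, and $T_i$ acts on it as the reflection
$\rho_i$ given by $\rho_i\alpha_i = -\alpha_i$ and
$\rho_i\alpha_j = \alpha_j + n_{ij}\alpha_i$. We call a class
\emph{positive} if it is nonzero and has nonnegative coordinates.

\subsection{Product systems}\label{sec:def ps}

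This subsection is needed only in Section~\ref{sec:algebras}. We use
the terminology of \cite[Section~2]{SY}. Let $(G,P)$ be quasi-lattice
ordered, and let $X$ be a compactly aligned product system over $P$ of
right-Hilbert $A$--$A$ bimodules. We assume that the left actions
$\phi_p : A \to \Ll(X_p)$ are injective. For $e \ne p \le r$, the map
$\iota^r_p : \Ll(X_p) \to \Ll(X_r)$ given by $K \mapsto K \otimes 1$
is then isometric, as is $\iota^r_e = \phi_r$ on $\Kk(X_e) = A$. We
put $\iota^r_p = 0$ if $p \not\le r$.

Let $i : X \to \Tc(X)$ be the universal Nica covariant representation,
with induced homomorphisms $i^{(p)}$ on $\Kk(X_p)$. The elements
$i(x)i(y)^*$ span a dense subspace of $\Tc(X)$. By
\cite[Proposition~5.10]{F}, $i(X_p)^*i(X_q)$ is zero if
$p \vee q = \infty$, and otherwise
\begin{equation}\label{eq:wick}
i(X_p)^*i(X_q) \subset
\clsp\, i(X_{p^{-1}(p \vee q)})\,i(X_{q^{-1}(p \vee q)})^*.
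\end{equation}

A statement holds \emph{for large $s$} if every $q \in P$ has an upper
bound $r$ such that the statement holds for all $s \ge r$. The
\emph{Cuntz-Nica-Pimsner algebra} $\NO{X}$ is the quotient of $\Tc(X)$
by the ideal generated by those finite sums $\sum_p i^{(p)}(K_p)$ for
which $\sum_p \iota^s_p(K_p) = 0$ for large $s$. It is graded by $G$,
and $\NOr{X}$ is the reduced cross-sectional algebra of the grading
\cite{CLSV}. We write $\theta : \Tc(X) \to \NOr{X}$ for the canonical
surjection and put $j = \theta \circ i$. By \cite[Theorem~4.1]{SY},
$j$ is injective on $A$. There is a faithful conditional expectation
$\Phi$ on $\NOr{X}$ which, for $x \in X_p$ and $y \in X_q$, fixes
$j(x)j(y)^*$ if $p = q$ and annihilates it otherwise.

\section{An action of the Artin group on a triangulated
category}\label{sec:action}

Throughout this section we fix a Coxeter matrix on a finite nonempty
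set $S$. Theorem~\ref{thm:twists}(4) supplies only relations of length
$2$ and $3$. Following \cite{Crisp, Paris}, we obtain the others by
letting each generator act as a product of commuting twists.

\begin{notation}\label{ntn:graph}
Let $N \ge 1$ be a common multiple of the numbers $m_{st} - 1$ for
which $m_{st} < \infty$. Choose disjoint sets $I_s$, $s \in S$, each
with $N$ elements. For each pair of distinct $s,t \in S$ we draw edges
between $I_s$ and $I_t$ as follows.

If $m = m_{st}$ is finite, we make $I_s \cup I_t$ into a disjoint
union of paths with $m - 1$ vertices, each alternating between $I_s$
and $I_t$. This is possible because two such paths, beginning on
opposite sides, together use $m - 1$ vertices from each side. If
$m_{st} = \infty$, we match $I_s$ with $I_t$ and join each matched
pair by two edges.

Finally we add one more vertex, joined to every other vertex by two
edges. The resulting graph $\Gamma$ is connected and is not a Dynkin
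diagram, so Theorem~\ref{thm:twists} applies to it. No edge joins two
vertices of $I_s$, so the order of the factors is immaterial in
\[
T_s = \prod_{i \in I_s} T_i \qquad\text{and}\qquad
\rho_s = \prod_{i \in I_s} \rho_i.
\]
We write $\Aa_s$ for the class of finite direct sums of objects $E_i$
with $i \in I_s$.
\end{notation}

We shall twice use a classical fact about the symmetric group on $m$
letters; see \cite[Chapter~V, \S6, Exercise~2]{Bou}. Let $x$ and $y$
be the products of the odd-numbered and of the even-numbered simple
transpositions. Then
\begin{equation}\label{eq:bipartite}
\parbox{0.82\textwidth}{the products $xyx\cdots$ and $yxy\cdots$ with
$m$ factors, written out in simple transpositions, are reduced words
for the longest permutation.}
\end{equation}

\begin{lemma}\label{lem:action}
With Notation~\ref{ntn:graph}, the following hold.
\begin{itemize}
\item[(D1)] If $i \in I_s$, then $T_sE_i \cong E_i[-1]$.
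\item[(D2)] If $j \notin I_s$, then $T_sE_j \in \Aa$ and there is an
    exact sequence
    \[
    0 \to E_j \to T_sE_j \to \bigoplus_{i \in I_s} E_i^{\,n_{ij}} \to 0.
    \]
\item[(D3)] The assignment $s \mapsto T_s$ extends to a homomorphism
    $g \mapsto T_g$ from $G$ to the group of isomorphism classes of
    exact autoequivalences of $\Dd$.
\end{itemize}
\end{lemma}
\begin{proof}
If $i$ and $i'$ are distinct elements of $I_s$, then
$T_{i'}E_i \cong E_i$ by \eqref{eq:single twist}. This gives (D1). For
(D2), apply the $T_i$, $i \in I_s$, one after another, using
\eqref{eq:single twist} each time. We find that $T_sE_j$ belongs to
$\Aa$ and contains $E_j$, and that the quotient has exactly the
composition factors displayed. The quotient is semisimple because
$\Hom(E_i,E_{i'}[1]) = 0$ for all $i,i' \in I_s$.

For (D3), suppose that $m = m_{st} < \infty$. Twists belonging to
different paths in $I_s \cup I_t$ commute, so it suffices to check
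\eqref{eq:artin} on each path. The twists along one path satisfy the
relations of the braid group on $m$ strands. Reduced words for the
same permutation represent the same braid, so the required relation
follows from \eqref{eq:bipartite}.
\end{proof}

\begin{rmk}\label{rmk:duality}
The opposite category $\Dd^{\rm op}$ has shift functor $[-1]$ and a
bounded $t$-structure with heart $\Aa^{\rm op}$, for which
$(\Dd^{\rm op})^{\ge n} = \Dd^{\le -n}$. The functors $T_s^{-1}$ on
$\Dd^{\rm op}$ again satisfy (D1)--(D3). Indeed,
$T_s^{-1}E_i \cong E_i[1]$ for $i \in I_s$, which is (D1). Applying
$T_s^{-1}$ to the sequence in (D2) and rotating gives an exact
sequence
\[
0 \to \bigoplus_{i \in I_s} E_i^{\,n_{ij}} \to T_s^{-1}E_j \to E_j \to 0
\]
in $\Aa$, which is (D2) in $\Aa^{\rm op}$. Condition (D3) holds
because $s \mapsto s^{-1}$ extends to an automorphism of $G$.

From now on we use only (D1)--(D3), Theorem~\ref{thm:twists}(1) and
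the equality $\End(E_i) = \CC$. So everything we prove has a dual
form.
\end{rmk}

\begin{lemma}\label{lem:monotone}
For every $p \in P$ and every integer $n$, we have
$T_p\Dd^{\ge n} \subset \Dd^{\ge n}$ and
$T_p^{-1}\Dd^{\le n} \subset \Dd^{\le n}$.
\end{lemma}
\begin{proof}
By (D1) and (D2), each $T_s$ carries every simple object into
$\Dd^{\ge 0}$. Since $T_s$ respects shifts and extensions, it
preserves $\Dd^{\ge n}$. This proves the first inclusion, and the
second is its dual.
\end{proof}

We next follow a simple object along an alternating word. The
computation is a version of the familiar one for the reflection
functors of Bernstein, Gelfand and Ponomarev \cite{BGP}.

\begin{lemma}\label{lem:rank two}
Let $s,t \in S$ be distinct, and let $i \in I_s$. Put $r_k = s$ for
even $k$ and $r_k = t$ for odd $k$, and let
\[
M_k = T_{r_k} \cdots T_{r_2}T_{r_1}E_i.
\]
If $1 \le k < m_{st}$, then $M_k$ belongs to $\Aa$ and has a subobject
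isomorphic to $E_j$ for some $j \in I_{r_{k+1}}$.
\end{lemma}
\begin{proof}
We first check that the class
$\rho_{r_k} \cdots \rho_{r_1}\alpha_i$ of $M_k$ is positive for
$k < m_{st}$. Only the connected component of $i$ in $I_s \cup I_t$
matters. If $m_{st} = \infty$, this component is a double edge, and
the two coordinates of the class are $k$ and $k+1$. If
$m_{st} < \infty$, the component is a path. Since $k + 1 \le m_{st}$,
\eqref{eq:bipartite} shows that on this path
$\rho_{r_k} \cdots \rho_{r_1}\rho_i$ is a reduced word. Hence
$\rho_{r_k} \cdots \rho_{r_1}\alpha_i$ is a positive root.

We now prove by induction that for $0 \le k < m_{st}$ the object $M_k$
belongs to $\Aa$ and fits into an exact sequence
\begin{equation}\label{eq:two layers}
0 \to V_k \to M_k \to W_k \to 0,
\qquad V_k \in \Aa_{r_{k+1}},\quad W_k \in \Aa_{r_k},
\end{equation}
with $V_k \ne 0$ if $k \ge 1$. This will prove the lemma. For $k = 0$
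take $V_0 = 0$ and $W_0 = M_0 = E_i$.

Let $1 \le k < m_{st}$, and abbreviate $T = T_{r_k}$, $V = V_{k-1}$
and $W = W_{k-1}$. By (D1) we have $TV \cong V[-1]$. By (D2) there is
an exact sequence $0 \to W \to TW \to Q \to 0$ with
$Q \in \Aa_{r_k}$. Applying $T$ to \eqref{eq:two layers} for $k - 1$
and rotating, we obtain a triangle
\[
M_k \to TW \xrightarrow{\,f\,} V.
\]
Here $f$ is a morphism in $\Aa$. Since $V$ is semisimple, we may write
$V = \im f \oplus V'$, and then
\[
M_k \cong \ker f \oplus V'[-1].
\]
The class of $M_k$ is positive, so $\ker f \ne 0$. Since
$\End(M_k) \cong \End(E_i) = \CC$, the object $M_k$ is indecomposable.
So $V' = 0$ and $M_k \cong \ker f \in \Aa$.

The objects $W$ and $V$ have no composition factor in common, so $f$
vanishes on $W$. Put $V_k = W$, and let $W_k$ be the kernel of the
induced map $Q \to V$. Since $r_{k-1} = r_{k+1}$, this gives
\eqref{eq:two layers}. Finally $W \ne 0$, because $TW$ contains
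$\ker f$.
\end{proof}

\section{Existence of least upper bounds}\label{sec:lub}

This section is devoted to our main result.

\begin{theorem}\label{thm:main}
Let $G$ be the Artin group of an arbitrary Coxeter matrix, and let $P$
be its Artin monoid.
\begin{enumerate}
\item\label{it:fractions} Let $a,b,c,d \in P$ satisfy
    $ab^{-1} = cd^{-1}$, and suppose that $ab^{-1}$ is in lowest
    terms. Then $c = au$ and $d = bu$ for some $u \in P$.
\item\label{it:lattice} Any two elements of $G$ with a common upper
    bound have a least one, and any two with a common lower bound have
    a greatest one.
\end{enumerate}
In particular, $(G,P)$ is a quasi-lattice ordered group.
\end{theorem}

Until the proof of the theorem we assume that $S$ is finite and
nonempty, and keep the notation of Section~\ref{sec:action}. In a
Coxeter group, an element has a reduced word ending in $s$ exactly
when it sends the simple root $\alpha_s$ to a negative root. We need
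the corresponding statement for $P$.

\begin{prop}\label{prp:descent}
Let $p \in P$, $s \in S$ and $i \in I_s$. Then
\begin{enumerate}
\item\label{it:last} $T_pE_i \in \Dd^{\ge 1}$ if and only if
    $p \in Ps$; and
\item\label{it:first} $T_p^{-1}E_i \in \Dd^{\le -1}$ if and only if
    $p \in sP$.
\end{enumerate}
\end{prop}
\begin{proof}
Statement~(\ref{it:first}) is the dual of~(\ref{it:last}) in the sense
of Remark~\ref{rmk:duality}, applied to the reversal of $p$. So we
prove only~(\ref{it:last}).

If $p = qs$ with $q \in P$, then $T_pE_i \cong T_qE_i[-1]$, which
belongs to $\Dd^{\ge 1}$ by Lemma~\ref{lem:monotone}.

We prove the converse by induction on the length of $p$, for all $s$
and $i$ at once. Suppose that $T_pE_i \in \Dd^{\ge 1}$. Then
$p \ne e$, so $p \in Pt$ for some $t \in S$. If $t = s$ we are done,
so suppose that $t \ne s$, and define $r_k$ and $M_k$ as in
Lemma~\ref{lem:rank two}. Let $k$ be the largest integer with
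$1 \le k \le m_{st}$ such that
\[
p = q\,r_k \cdots r_2r_1 \quad\text{for some } q \in P.
\]
It exists even if $m_{st} = \infty$, since $k$ is at most the length
of $p$. If $k = m_{st}$, then $p \in Ps$ by \eqref{eq:artin}.

Suppose that $k < m_{st}$. By Lemma~\ref{lem:rank two} there is an
exact sequence $0 \to E_j \to M_k \to L \to 0$ in $\Aa$ with
$j \in I_{r_{k+1}}$. Rotating it and applying $T_q$ gives a triangle
\[
T_qL[-1] \to T_qE_j \to T_qM_k.
\]
The first term belongs to $\Dd^{\ge 1}$ by Lemma~\ref{lem:monotone}.
The third is isomorphic to $T_pE_i$, so it belongs to $\Dd^{\ge 1}$ as
well. Hence $T_qE_j \in \Dd^{\ge 1}$. Since $q$ is shorter than $p$,
the inductive hypothesis gives $q \in Pr_{k+1}$. This contradicts the
choice of $k$.
\end{proof}

The next proposition passes from $P$ to $G$. Its use of a simple
quotient of extremal cohomology is familiar from tilting and silting
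theory; compare \cite{AI}. The point is that the letter $s$ is read
off from the functor $T_g$, and so does not depend on the upper bound
$c$.

\begin{prop}\label{prp:common letter}
Let $g = ab^{-1}$ be a fraction in lowest terms with $a \ne e$. Then
there exists $s \in S$ such that every $c \in P$ with $g \le c$
belongs to $sP$.
\end{prop}
\begin{proof}
Choose $t \in S$ with $a \in Pt$, and choose $j \in I_t$. The fraction
is in lowest terms, so $b \notin Pt$. By Lemma~\ref{lem:monotone} and
Proposition~\ref{prp:descent}(\ref{it:last}),
\[
T_aE_j \in \Dd^{\ge 1}, \qquad T_bE_j \in \Dd^{\ge 0}
\qquad\text{and}\qquad H^0(T_bE_j) \ne 0.
\]
Let $E$ be a simple subobject of $H^0(T_bE_j)$, and put $Y = T_gE$.
Since $gb = a$, we have
\[
\Hom(Y,T_aE_j) \cong \Hom(E,T_bE_j) \cong \Hom(E,H^0(T_bE_j)) \ne 0.
\]
There are no nonzero morphisms from $\Dd^{\le 0}$ to $\Dd^{\ge 1}$. So
the largest integer $n$ for which $H^n(Y) \ne 0$ satisfies $n \ge 1$.

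Choose a simple quotient $E_i$ of $H^n(Y)$, and complete the composite
$Y \to H^n(Y)[-n] \to E_i[-n]$ to a triangle
\begin{equation}\label{eq:top}
Y' \to Y \to E_i[-n].
\end{equation}
The map $H^n(Y) \to E_i$ is surjective, so the long exact cohomology
sequence shows that $Y' \in \Dd^{\le n}$.

Now let $c \in P$ satisfy $g \le c$, and put $d = g^{-1}c \in P$. By
Lemma~\ref{lem:monotone},
\[
T_c^{-1}Y \cong T_d^{-1}E \in \Dd^{\le 0} \subset \Dd^{\le n-1}
\qquad\text{and}\qquad
T_c^{-1}Y'[1] \in \Dd^{\le n-1}.
\]
By \eqref{eq:top}, $T_c^{-1}E_i[-n]$ is an extension of these two
objects, so it belongs to $\Dd^{\le n-1}$. That is,
\begin{equation}\label{eq:negative}
T_c^{-1}E_i \in \Dd^{\le -1}
\quad\text{for every } c \in P \text{ with } g \le c.
\end{equation}
Lemma~\ref{lem:support} below, with $R = S$, shows that $i$ is not the
extra vertex of $\Gamma$. So $i \in I_s$ for some $s \in S$. By
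\eqref{eq:negative} and Proposition~\ref{prp:descent}(\ref{it:first}),
this $s$ has the required property.
\end{proof}

\begin{lemma}\label{lem:support}
Let $R \subset S$, and put $I_R = \bigcup_{s \in R} I_s$. If
$g \in G_R$, $M \in \Aa$ and $n \ne 0$, then every composition factor
of $H^n(T_gM)$ has the form $E_i$ with $i \in I_R$.
\end{lemma}
\begin{proof}
Let $\Cc$ be the class of objects whose cohomology in nonzero degrees
has only such composition factors. It is closed under extensions. It
is generated under extensions by the objects $E_j$ with $j \in I$,
together with all shifts of the $E_i$ with $i \in I_R$. For $s \in R$,
conditions (D1) and (D2) and their duals show that $T_s$ and
$T_s^{-1}$ carry these generators into $\Cc$. Hence
$T_g\Cc \subset \Cc$, and $\Cc$ contains $\Aa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For~(\ref{it:fractions}), fix positive words for $a$, $b$, $c$ and
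$d$. The equation $ab^{-1} = cd^{-1}$ is a consequence of finitely
many of the relations \eqref{eq:artin}. It therefore holds in the
Artin group on some finite subset of $S$, where $ab^{-1}$ is still in
lowest terms. So we may assume that $S$ is finite.

We show that $c \in aP$ by induction on the length of $a$. This is
clear if $a = e$. Otherwise put $g = ab^{-1}$. Both $a = gb$ and
$c = gd$ are upper bounds of $g$. By
Proposition~\ref{prp:common letter} there are $s \in S$ and
$a',c' \in P$ with $a = sa'$ and $c = sc'$. Then
$a'b^{-1} = c'd^{-1}$, and $a'b^{-1}$ is in lowest terms. The
inductive hypothesis gives $c' = a'u$ for some $u \in P$. Hence
$c = au$, and $d = g^{-1}c = bu$.

For~(\ref{it:lattice}), let $g,h \in G$ have a common upper bound $x$.
Then
\[
h^{-1}g = (h^{-1}x)(g^{-1}x)^{-1}
\]
is a fraction of positive elements. Write it in lowest terms as
$ab^{-1}$. The common upper bounds of $e$ and $h^{-1}g$ are the
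elements $c \in P$ such that $h^{-1}g = cd^{-1}$ for some $d \in P$.
By~(\ref{it:fractions}), they form the set $aP$. The order is
invariant under left multiplication, so $ha$ is the least upper bound
of $g$ and $h$. The automorphism $s \mapsto s^{-1}$ of $G$ reverses
the order, and this gives the statement about lower bounds.

Finally, suppose that $g$ and $h$ have a common upper bound in $P$.
Two applications of~(\ref{it:lattice}) show that $\{g,h,e\}$ has a
least upper bound. This is the least upper bound of $g$ and $h$ in
$P$.
\end{proof}

\begin{cor}\label{cor:cross}
In every Artin group, every solution of \eqref{eq:four} has the form
\eqref{eq:cross}, and every element of $PP^{-1}$ has exactly one
expression in lowest terms. If $S$ is finite, $R \subset S$, and
$ab^{-1} \in G_R$ is in lowest terms, then $a,b \in P_R$.
\end{cor}
\begin{proof}
Write the common value in \eqref{eq:four} in lowest terms as
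$xy^{-1}$, and apply Theorem~\ref{thm:main}(\ref{it:fractions}) twice.
This gives \eqref{eq:cross}. If $ab^{-1}$ is itself in lowest terms,
then $u = e$, which proves uniqueness.

If $g = ab^{-1} \in G_R$ and $a \ne e$, then by
Lemma~\ref{lem:support} the letter $s$ found in
Proposition~\ref{prp:common letter} belongs to $R$. Replacing $g$ by
$s^{-1}g$ and arguing by induction, we obtain $a \in P_R$. The same
argument for $g^{-1}$ gives $b \in P_R$.
\end{proof}

\begin{rmk}
Corollary~\ref{cor:cross} settles Dehornoy's conjecture at depth four.
Our argument says nothing about greater depths, and it does not solve
the word problem in $G$. The induction terminates only because the
element under consideration is already known to be a fraction.
\end{rmk}

\section{Consequences for $C^*$-algebras}\label{sec:algebras}

We first record what Theorem~\ref{thm:main} says about the Toeplitz
algebra of an Artin monoid. We then prove a uniqueness theorem for
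product systems over any quasi-lattice ordered group, and apply it to
Artin groups.

\subsection{Toeplitz algebras of Artin monoids}

Let $(G,P)$ be an Artin group with its positive monoid. Let $\lambda$
be the left regular representation of $G$, let $1_P$ be the projection
of $\ell^2(G)$ onto $\ell^2(P)$, and put $V_p = 1_P\lambda_p1_P$ for
$p \in P$. The $V_p$ generate the reduced semigroup $C^*$-algebra
$C^*_\lambda(P)$. Li's \emph{Toeplitz condition} \cite{Li1} asks that
every nonzero operator $1_P\lambda_g1_P$ be a product of the $V_p$ and
their adjoints.

\begin{cor}\label{cor:toeplitz}
For every Artin group and every $g \in G$,
\[
1_P\lambda_g1_P =
\begin{cases}
V_aV_b^* & \text{if $g = ab^{-1}$ in lowest terms,}\\
0 & \text{if $g \notin PP^{-1}$.}
\end{cases}
\]
In particular $P \subset G$ satisfies the Toeplitz condition, and
$C^*_\lambda(P)$ contains the compression to $\ell^2(P)$ of every
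element of $C^*_r(G)$.
\end{cor}
\begin{proof}
For $d \in P$, the operator $1_P\lambda_g1_P$ sends $\delta_d$ to
$\delta_{gd}$ if $gd \in P$, and to $0$ otherwise. If $gd \in P$, then
$g \in PP^{-1}$. If $g = ab^{-1}$ in lowest terms, then
Theorem~\ref{thm:main}(\ref{it:fractions}) shows that $gd \in P$
exactly when $d = bu$ for some $u \in P$, and in that case $gd = au$.
\end{proof}

By \cite{Li1}, it follows that $C^*_\lambda(P)$ is a full corner in
$D \rtimes_r G$, where $D \subset \ell^\infty(G)$ is generated by the
indicator functions of the sets $gP$. Lengths are bounded on any
subset of $P$ with an upper bound, so such a subset, if nonempty, has
a maximal element. Hence \cite[Theorem~4.1]{SY} now applies to every
compactly aligned product system over every Artin monoid.

\subsection{A uniqueness theorem for Cuntz-Nica-Pimsner algebras}

In this subsection $(G,P)$ is any quasi-lattice ordered group, and $X$
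is as in Section~\ref{sec:def ps}.

\begin{dfn}
The \emph{core} of $P$ is
\[
P_c = \{p \in P : p \vee q < \infty \text{ for all } q \in P\}.
\]
We write $\Tt_c$ for the $C^*$-subalgebra of $\Tc(X)$ generated by the
spaces $i(X_p)$ with $p \in P_c$.
\end{dfn}

The core was introduced in \cite{CL2}. For boundary quotients of
semigroup $C^*$-algebras, Starling \cite{Starling} showed that it
detects faithfulness; see also \cite{LS}. The following theorem
carries that idea over to arbitrary coefficients.

\begin{theorem}\label{thm:uniqueness}
Let $(G,P)$ be a quasi-lattice ordered group, and let $X$ be a
compactly aligned product system over $P$ with injective left actions.
Let $\pi$ be a homomorphism of $\Tc(X)$ such that
$\ker\pi \cap \Tt_c \subset \ker\theta$. Then
$\ker\pi \subset \ker\theta$.
\end{theorem}

Call a pair $(p,q)$ in $P$ \emph{settled} if either
$p \vee q = \infty$, or $pt \vee qt < \infty$ for all $t \in P$. For
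every pair $(p,q)$ there is some $t \in P$ for which $(pt,qt)$ is
settled. If $(p,q)$ is settled, then so is every $(pt,qt)$.

\begin{lemma}\label{lem:settled}
If $(p,q)$ is settled, then $i(X_p)^*i(X_q) \subset \Tt_c$.
\end{lemma}
\begin{proof}
If $p \vee q = \infty$, the product is zero. Otherwise write
$p \vee q = pp' = qq'$, and let $t \in P$. The element $pt \vee qt$ is
an upper bound of both $pt$ and $pp'$, so $t \vee p' < \infty$. Thus
$p' \in P_c$, and likewise $q' \in P_c$. Now apply \eqref{eq:wick}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniqueness}]
The hypothesis implies that $\|\theta(w)\| \le \|\pi(w)\|$ for
$w \in \Tt_c$. We shall show that
\begin{equation}\label{eq:estimate}
\|\Phi(\theta(z))\| \le \|\pi(z)\| \quad\text{for all } z \in \Tc(X).
\end{equation}
This suffices: if $\pi(z) = 0$, then \eqref{eq:estimate} for $z^*z$
and faithfulness of $\Phi$ give $\theta(z) = 0$.

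By continuity we may suppose that $z$ is a finite sum
$\sum_l i(x_l)i(y_l)^*$ with $x_l \in X_{p_l}$ and $y_l \in X_{q_l}$.
Let $z_0$ be the sum of the terms with $p_l = q_l$, so that
$\Phi(\theta(z)) = \theta(z_0)$. Let $F \subset P$ be a finite set
which contains the $p_l$ and $q_l$, and contains $p \vee q$ whenever
$p,q \in F$ and $p \vee q < \infty$. Then
\[
B_F = \sum_{p \in F} i^{(p)}(\Kk(X_p))
\]
contains $z_0$. It is a $C^*$-algebra, as in \cite{CLSV}: if we adjoin
the summands one at a time, larger elements of $F$ first, then by Nica
covariance each step adds a $C^*$-subalgebra to a closed ideal.

Say that $r \in P$ \emph{decides} $F$ if each $p \in F$ satisfies
either $p \le r$ or $p \vee r = \infty$. Every element of $P$ has an
upper bound which decides $F$: run through $F$, taking the least upper
bound with each element whenever this is possible. If $r$ decides $F$
and $s \ge r$, then $s$ decides $F$ and dominates the same elements of
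$F$ as $r$ does.

Restricting the Fock representation to $X_r$ gives a homomorphism
\[
\kappa_r : B_F \to \Ll(X_r), \qquad
\kappa_r\Big(\sum_p i^{(p)}(K_p)\Big) = \sum_p \iota^r_p(K_p).
\]
If $w \in B_F$ and $\kappa_r(w) = 0$ for every $r$ which decides $F$,
then $\kappa_s(w) = 0$ for large $s$, and so $\theta(w) = 0$.
Therefore
\begin{equation}\label{eq:core norm}
\|\theta(z_0)\| \le \sup\{\|\kappa_r(z_0)\| : r \text{ decides } F\}.
\end{equation}

Fix $r$ which decides $F$. Treating the indices $l$ one at a time, we
can find $s \ge r$ such that $(p_l^{-1}s, q_l^{-1}s)$ is settled
whenever $p_l,q_l \le r$. We have
$\kappa_s(z_0) = \iota^s_r(\kappa_r(z_0))$, and hence
$\|\kappa_s(z_0)\| = \|\kappa_r(z_0)\|$.

Let $u,v \in X_s$ have norm at most $1$, and put $w = i(u)^*z\,i(v)$.
The $l$th term of $w$ is zero unless $p_l,q_l \le r$. In that case it
belongs to $i(X_{p_l^{-1}s})^*i(X_{q_l^{-1}s})$. So $w \in \Tt_c$ by
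Lemma~\ref{lem:settled}. Since $s$ decides $F$, we also have
\[
\Phi(\theta(w)) = j(u)^*\theta(z_0)j(v)
= j\big(\langle u, \kappa_s(z_0)v\rangle_A\big).
\]
As $j$ is isometric on $A$, it follows that
\[
\|\langle u, \kappa_s(z_0)v\rangle_A\|
\le \|\theta(w)\| \le \|\pi(w)\| \le \|\pi(z)\|.
\]
Taking the supremum over $u$ and $v$ gives
$\|\kappa_r(z_0)\| \le \|\pi(z)\|$. With \eqref{eq:core norm}, this
proves \eqref{eq:estimate}.
\end{proof}

\subsection{Co-universality and boundary quotients}\label{sec:boundary}

By Theorem~\ref{thm:main}, we may apply Theorem~\ref{thm:uniqueness}
to any Artin group. It remains to identify the core.

\begin{lemma}\label{lem:core}
Let $P$ be an Artin monoid with finite generating set $S$, and let $R$
be the union of the spherical components of $S$. Then $P_c = P_R$.
\end{lemma}
\begin{proof}
We have $P \cong P_R \times P_{S \setminus R}$, and any two elements
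of $P_R$ have an upper bound. So $P_R \subset P_c$.

If $pq \in P_c$ with $p,q \in P$, then $p \in P_c$ because $p \le pq$.
Also $q \in P_c$, because $pq \vee px < \infty$ for every $x \in P$.
So every letter of an element of $P_c$ lies in $P_c$, and it suffices
to show that $S \cap P_c \subset R$.

Let $s \in S \cap P_c$, and let $t \in S \setminus \{s\}$ satisfy
$m_{st} \ge 3$. Since $s \vee t < \infty$, the number $m_{st}$ is
finite, and $s \vee t = tw$ where $w = st\cdots$ has
$m_{st} - 1 \ge 2$ letters. For $x \in P$, the element $s \vee tx$ is
an upper bound of $tw$ and $tx$, so $w \vee x < \infty$. Thus
$w \in P_c$, and hence $t \in P_c$. It follows that $P_c$ contains the
whole component of $s$. Any finite subset of $P_c$ has an upper bound,
so this component is spherical.
\end{proof}

As in \cite{SY}, $\CC^P$ denotes the product system with
one-dimensional fibres and the multiplication of $\CC$. We call $X$
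\emph{minimal} if $A \ne 0$ and the only ideals $J$ of $A$ with
$\langle X_p, J \cdot X_p\rangle_A \subset J$ for all $p$ are $0$ and
$A$. This holds, for example, whenever $A$ is simple.

\begin{cor}\label{cor:simple}
Let $P$ be an Artin monoid with finite generating set $S$. In
\textup{(2)} and \textup{(3)}, let $X$ range over the compactly
aligned product systems over $P$ with injective left actions. The
following are equivalent.
\begin{enumerate}
\item No component of $S$ is spherical.
\item For every $X$, and every Nica covariant representation $\psi$ of
    $X$ which is injective on $A$, there is a homomorphism of
    $C^*(\psi(X))$ onto $\NOr{X}$ carrying each $\psi(x)$ to $j(x)$.
\item For every minimal $X$, the algebra $\NOr{X}$ is simple.
\item The algebra $\NOr{\CC^P}$ is simple.
\end{enumerate}
\end{cor}
\begin{proof}
Suppose that (1) holds. Then $P_c = \{e\}$ by Lemma~\ref{lem:core}, so
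$\Tt_c = i(A)$. Theorem~\ref{thm:uniqueness}, applied to the
homomorphism of $\Tc(X)$ induced by $\psi$, gives (2).

Suppose that (2) holds, let $X$ be minimal, and let $\mathcal I$ be a
proper ideal of $\NOr{X}$. The ideal
$J = \{a \in A : j(a) \in \mathcal I\}$ satisfies
$\langle X_p, J \cdot X_p\rangle_A \subset J$ for all $p$. It is not
$A$, because $j(A)$ generates $\NOr{X}$ as an ideal. So $J = 0$. By
(2), the quotient map $\NOr{X} \to \NOr{X}/\mathcal I$ has a left
inverse, so $\mathcal I = 0$. This proves (3), of which (4) is a
special case.

Finally, suppose that $S$ has a spherical component $R$, and let
$z \ne e$ be central in $P_R$. Then $z$ is central in $P$ and belongs
to $P_c$. Let $W_p$, $p \in P$, be the generating isometries of
$\NOr{\CC^P}$. Every $q \in P$ has the upper bound $q \vee z$, so
$z \le s$ for large $s$. The defining relations of $\NO{\CC^P}$
therefore give $W_zW_z^* = 1$. Thus $W_z$ is a unitary commuting with
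every $W_p$, and so it is central. It is not a scalar, since
$\Phi(W_z) = 0$. Hence (4) fails.
\end{proof}

\begin{rmk}
A finitely generated right-angled Artin group satisfies (1) exactly
when its centre is trivial. So Corollary~\ref{cor:simple} extends the
simplicity theorem of Crisp and Laca used in \cite[Section~5.4]{SY} to
all finitely generated Artin groups and to arbitrary coefficient
algebras. We do not claim the scalar case as new: the ideal structure
of $C^*_\lambda(P)$ for Artin monoids has been studied by Li
\cite{Li2}, using methods which do not require Theorem~\ref{thm:main}.
\end{rmk}

\begin{thebibliography}{00}

\bibitem{AI} T. Aihara and O. Iyama, \emph{Silting mutation in
    triangulated categories}, J. London Math. Soc. {\bf 85} (2012),
    633--668.

\bibitem{AM} T. Aihara and Y. Mizuno, \emph{Classifying tilting
    complexes over preprojective algebras of Dynkin type}, Algebra
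    Number Theory {\bf 11} (2017), 1287--1315.

\bibitem{BGP} I. N. Bernstein, I. M. Gelfand and V. A. Ponomarev,
    \emph{Coxeter functors and Gabriel's theorem}, Russian Math.
    Surveys {\bf 28} (1973), no.~2, 17--32.

\bibitem{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie,
    Chapitres 4, 5 et 6}, Hermann, Paris, 1968.

\bibitem{BT} C. Brav and H. Thomas, \emph{Braid groups and Kleinian
    singularities}, Math. Ann. {\bf 351} (2011), 1005--1017.

\bibitem{BS} E. Brieskorn and K. Saito, \emph{Artin-Gruppen und
    Coxeter-Gruppen}, Invent. Math. {\bf 17} (1972), 245--271.

\bibitem{BIRS} A. B. Buan, O. Iyama, I. Reiten and J. Scott,
    \emph{Cluster structures for 2-Calabi-Yau categories and unipotent
    groups}, Compos. Math. {\bf 145} (2009), 1035--1079.

\bibitem{CLSV} T. M. Carlsen, N. S. Larsen, A. Sims and S. T.
    Vittadello, \emph{Co-universal algebras associated to product
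    systems, and gauge-invariant uniqueness theorems}, Proc. London
    Math. Soc. {\bf 103} (2011), 563--600.

\bibitem{Crisp} J. Crisp, \emph{Injective maps between Artin groups},
    Geometric group theory down under (Canberra, 1996), 119--137, de
    Gruyter, Berlin, 1999.

\bibitem{CL1} J. Crisp and M. Laca, \emph{On the Toeplitz algebras of
    right-angled and finite-type Artin groups}, J. Austral. Math. Soc.
    {\bf 72} (2002), 223--245.

\bibitem{CL2} J. Crisp and M. Laca, \emph{Boundary quotients and
    ideals of Toeplitz $C^*$-algebras of Artin groups}, J. Funct.
    Anal. {\bf 242} (2007), 127--156.

\bibitem{Deh1} P. Dehornoy, \emph{Multifraction reduction I: the 3-Ore
    case and Artin-Tits groups of type FC}, J. Comb. Algebra {\bf 1}
    (2017), 185--228.

\bibitem{Deh2} P. Dehornoy, \emph{Multifraction reduction II:
    conjectures for Artin-Tits groups}, J. Comb. Algebra {\bf 1}
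    (2017), 229--287.

\bibitem{Del} P. Deligne, \emph{Les immeubles des groupes de tresses
    g\'en\'eralis\'es}, Invent. Math. {\bf 17} (1972), 273--302.

\bibitem{DKKLL} A. Dor-On, E. T. A. Kakariadis, E. Katsoulis, M. Laca
    and X. Li, \emph{$C^*$-envelopes for operator algebras with a
    coaction and co-universal $C^*$-algebras for product systems},
    Adv. Math. {\bf 400} (2022), 108286.

\bibitem{F} N. J. Fowler, \emph{Discrete product systems of Hilbert
    bimodules}, Pacific J. Math. {\bf 204} (2002), 335--375.

\bibitem{Ikeda} A. Ikeda, \emph{Stability conditions for preprojective
    algebras and root systems of Kac-Moody Lie algebras}, preprint,
    2014.

\bibitem{Jensen} L. T. Jensen, \emph{The 2-braid group and Garside
    normal form}, Math. Z. {\bf 286} (2017), 491--520.

\bibitem{LS} M. Laca and C. F. Sehnem, \emph{Toeplitz algebras of
    semigroups}, Trans. Amer. Math. Soc. {\bf 375} (2022), 7443--7507.

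\bibitem{Li1} X. Li, \emph{Nuclearity of semigroup $C^*$-algebras and
    the connection to amenability}, Adv. Math. {\bf 244} (2013),
    626--662.

\bibitem{Li2} X. Li, \emph{Left regular representations of Garside
    categories I. $C^*$-algebras and groupoids}, Glasgow Math. J.
    {\bf 65} (2023), S53--S86.

\bibitem{Nica} A. Nica, \emph{$C^*$-algebras generated by isometries
    and Wiener-Hopf operators}, J. Operator Theory {\bf 27} (1992),
    17--52.

\bibitem{Paris} L. Paris, \emph{Artin monoids inject in their groups},
    Comment. Math. Helv. {\bf 77} (2002), 609--637.

\bibitem{Sehnem} C. F. Sehnem, \emph{On $C^*$-algebras associated to
    product systems}, J. Funct. Anal. {\bf 277} (2019), 558--593.

\bibitem{ST} P. Seidel and R. Thomas, \emph{Braid group actions on
    derived categories of coherent sheaves}, Duke Math. J. {\bf 108}
    (2001), 37--108.

\bibitem{SY} A. Sims and T. Yeend, \emph{$C^*$-algebras associated to
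    product systems of Hilbert bimodules}, J. Operator Theory {\bf 64}
    (2010), 349--376.

\bibitem{Starling} C. Starling, \emph{A new uniqueness theorem for the
    tight $C^*$-algebra of an inverse semigroup}, C. R. Math. Acad.
    Sci. Soc. R. Can. {\bf 44} (2022), 88--112.

\end{thebibliography}
\end{document}
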